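\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\numberwithin{table}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{qstn}{Question}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\PrePer}{PrePer}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\ord}{ord}

\title[Uniform boundedness with a critical 2-cycle]{Uniform boundedness over number fields for quadratic maps with a critical 2-cycle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a number field not containing $\sqrt{-3}$. We prove unconditionally that quadratic maps over $K$ with a periodic critical point of period 2 have a uniformly bounded number of $K$-rational preperiodic points. If $K$ has a real place, the bound depends only on the degree of $K$. Outside finitely many conjugacy classes, these maps have at most 11 such points, forming one of 12 explicit graphs, and we determine which graphs occur infinitely often. We extend the uniform bound to maps whose 2-cycle has a given multiplier $\lambda$, provided that $(\lambda-1)(\lambda+3)$ is not a square in $K$.
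\end{abstract}

\maketitle

\section{Introduction}

Let $\phi$ be an endomorphism of $\PP^1$ of degree at least $2$ over a field $K$. A point $P$ is \emph{periodic} if an iterate $\phi^n$ fixes it, and the least such $n\geq1$ is its \emph{period}. It is \emph{preperiodic} if its forward orbit is finite, and the number of steps it takes to reach a periodic point is its \emph{preperiod}. When $K$ is a number field, the set $\PrePer(\phi,K)$ of $K$-rational preperiodic points is finite by Northcott's theorem, and the arrows $P\to\phi(P)$ turn it into the \emph{preperiodicity graph} of $\phi$ over $K$. Morton and Silverman~\cite{MS} conjectured that the size of this graph is bounded in terms of $\deg\phi$ and $[K:\QQ]$.

For endomorphisms of degree $2$, or \emph{quadratic maps}, the first families to consider are those with a periodic critical point. Period $1$ gives the quadratic polynomials, whose graphs over $\QQ$ were classified by Poonen~\cite{Po1} under a conjectural bound on periods. Canci and Vishkautsan~\cite{CV} treated maps over $\QQ$ with a rational critical point of period $2$. Assuming that these maps have no rational point of period at least $7$, they found exactly $13$ graphs, with at most $9$ vertices. Dunaisky and Krumm~\cite{DK} extended this to critical points that need not be rational, keeping the assumption on periods. Here we study the same family over number fields, with no unproved assumption.

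\begin{thm}\label{thm:ub}
Let $K$ be a number field with $\sqrt{-3}\notin K$. There is a constant $B$ such that $\#\PrePer(\phi,K)\leq B$ for every quadratic map $\phi$ over $K$ with a periodic critical point of period $2$.

The constant depends only on $[K:\QQ]$ and on the rational prime below any one place of $K$ whose residue field has $q\equiv2\pmod3$ elements. If $K$ has a real place, in particular if $[K:\QQ]$ is odd, then $B$ depends only on $[K:\QQ]$.
\end{thm}

So only finitely many graphs occur over $K$. We can list those that occur infinitely often. Conjugacy classes are taken over $\overline K$.

\begin{thm}\label{thm:graphs}
Let $K$ be a number field with $\sqrt{-3}\notin K$. Outside finitely many conjugacy classes, a quadratic map over $K$ with a periodic critical point of period $2$ has one of the $12$ preperiodicity graphs of Table~\ref{table}, and hence at most $11$ preperiodic points in $\PP^1(K)$. A graph of the table is realized by infinitely many classes if and only if the condition in the last column holds.
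\end{thm}

Thus the optimal bound outside a finite set of classes is $11$ if $-1$ is a sum of two squares in $K$ or $Y^2+XY+Y=X^3+X^2$ has positive rank over $K$, and it is $9$ otherwise. The last assertion of the theorem also answers the question in \cite[\S1]{CV} on graphs realized by infinitely many classes.

Apart from the twists of $z^{-2}$, our maps are conjugate over the base field to
\[
f_a(w)=\frac{a}{w(w-1)},\qquad a\neq0.
\]
The bound on periods comes from a single place of $K$, and we determine exactly which places give one. For a finite extension of $\QQ_p$, we write $e$ for the absolute ramification index and $q$ for the size of the residue field.

\begin{thm}\label{thm:local}
Let $L$ be a completion of a number field. The periods of the $L$-rational periodic points of the maps $f_a$, $a\in L^*$, are bounded if and only if $L=\RR$ or $L$ is non-archimedean with $q\equiv2\pmod3$. They are at most $2$ in the first case and at most $4eq^2$ in the second.
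\end{thm}

Over $\QQ$, the elementary real case already supplies the hypothesis of \cite{CV}. For totally imaginary fields we need the $p$-adic case, which allows arbitrarily bad reduction. Its proof also applies to Milnor's curves $\Per_2(\lambda)$ of quadratic maps whose $2$-cycle has multiplier $\lambda$, whose study was proposed in \cite{CV}.

\begin{thm}\label{thm:lambda}
Let $K$ be a number field, and let $\lambda\in K$ be such that $(\lambda-1)(\lambda+3)$ is not a square in $K$. Then $\#\PrePer(\phi,K)$ is bounded in terms of $K$ and $\lambda$, for all quadratic maps $\phi$ over $K$ having a $2$-cycle of multiplier $\lambda$. The periods are at most $4eq^{12}$, where $e$ and $q$ belong to any place of odd residue characteristic at which $(\lambda-1)(\lambda+3)$ is a nonsquare unit.
\end{thm}

Our bounds on periods are effective. The bounds on the number of points rest on theorems of Faltings and are not. We also fall short of the full Morton--Silverman conjecture for this family.

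\begin{qstn}
Does the bound of Theorem~\ref{thm:ub} exist when $\sqrt{-3}\in K$? Can it be made to depend only on the degree for totally imaginary fields?
\end{qstn}

By Proposition~\ref{prop:tails} below, it would suffice to bound the periods. When $\sqrt{-3}\in K$, Theorem~\ref{thm:local} shows that they are unbounded over every completion of $K$.

We now mention related work. The closest result is due to Zhang~\cite{Zh}, who proved uniform boundedness for $z^d+c$ over each number field when $d\geq4$, and over each number field not containing $\sqrt{-3}$ when $d=3$. For $d=3$ he too uses a place that is inert in $K(\sqrt{-3})$; there, bad reduction leaves at most one finite periodic point. Ingram~\cite{In} and Pasten~\cite{Pa} had constructed special polynomial families with uniform bounds, and Looper~\cite{Lo} obtained conditional bounds for $z^d+c$. Doyle and Poonen~\cite{DP} showed how to pass from periods to preperiods for $z^d+c$ by means of gonality, and we follow their method. Ji and Xie~\cite{JX} proved that the gonality of dynatomic curves tends to infinity in every non-isotrivial one-parameter family. Their work also yields Proposition~\ref{prop:tails}, but we rely on it only for the preperiods in Theorem~\ref{thm:lambda}. Theorem~\ref{thm:graphs} requires the exact list of curves of genus at most $1$. The topology of the curves of marked cycles in our family is described in~\cite{DMST}.

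Finally, the degeneration of $f_a^2$ to $w-w^2$ as $a\to0$, which underlies several of our arguments, is one of the rescaling limits studied by Epstein~\cite{Ep} and Kiwi~\cite{Ki}. Our transversality proofs adapt the quadratic differential method of Thurston, Epstein and Levin~\cite{Le}, in the form given by Buff and Tan~\cite{BT}.

\section{Background}

A quadratic map $\phi$ over a field $K$ of characteristic $0$ has two critical points and at most one $2$-cycle. If both points of that cycle are critical, then $\phi$ is conjugate to $z^{-2}$ over an extension of degree at most $6$. If just one is critical, then this point, its image and its non-periodic preimage are $K$-rational. Moving them to $\infty,0,1$ turns $\phi$ into $f_a$ for a unique $a\in K^*$. This is the normal form $(1-z)/(az^2)$ of \cite{CV} in the coordinate $w=1/z$.

Write $f=f_a$. We have $1\mapsto\infty\mapsto0\mapsto\infty$ and $f(1-w)=f(w)$. The second critical point is $1/2$, with image $-4a$. We will use the identities
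\begin{gather}
f(y)=u\iff(2y-1)^2=1+4a/u,\label{eq:pre}\\
f^2(w)=\frac{w(1-w)}{1-f(w)},\label{eq:second}\\
\frac{f(x)-f(y)}{x-y}=\frac{f(y)(1-x-y)}{x(x-1)}.\label{eq:diff}
\end{gather}
A cycle $w_0,\dots,w_{N-1}$ other than $\{0,\infty\}$ avoids $0,1,\infty$ and satisfies
\begin{equation}\label{eq:cycle}
w_{i+1}w_i(w_i-1)=a,\qquad (f^N)'(w_0)=\prod_{i=0}^{N-1}\frac{1-2w_i}{w_i-1}.
\end{equation}
Put $\rho(w)=w-w^2$.

\begin{lem}\label{lem:size}
Let $|\cdot|$ be a non-archimedean absolute value.
\begin{enumerate}
\item[(a)] Every preperiodic point $w\neq\infty$ satisfies $|w|\leq\max(1,|a|^{1/2})$.
\item[(b)] If $|a|>1$, every periodic point $w\neq0,\infty$ satisfies $|w|=|a|^{1/3}$.
\item[(c)] If $|a|<1$ and the residue characteristic is $0$, no preperiodic point reduces to $1/2$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) If $|w|$ is larger, then $|f(w)|<1$, so $|f^2(w)|=|w|^2$ by \eqref{eq:second}. The orbit is then infinite.

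(b) Let $w$ have the largest absolute value in its cycle. If $|w|>|a|^{1/3}$, then $|1-f(w)|<|w|$ and so $|f^2(w)|>|w|$, which is impossible. Thus $|w_i|\leq|a|^{1/3}$ along the cycle, and \eqref{eq:cycle} forces equality.

(c) If $w$ reduces to $1/2$, then $f^{2k}(w)$ reduces to $\rho^k(1/2)$ by \eqref{eq:second}. These positive rational numbers are strictly decreasing.
\end{proof}

\begin{lem}[cf.\ {\cite[\S4]{CV}}]\label{lem:three}
A field containing a $3$-cycle of $f$ contains $\sqrt{-3}$.
\end{lem}

\begin{proof}
Put $\zeta=a/(w_0w_1w_2)$. By \eqref{eq:cycle} we have $w_i=\zeta w_{i-1}+1$. The slope of an affine map with a $3$-cycle is a primitive cube root of unity.
\end{proof}

A complex cycle is \emph{parabolic} if its multiplier is a root of unity.

\begin{lem}\label{lem:parabolic}
Let $a_0\in\CC^*$.
\begin{enumerate}
\item[(a)] The map $f_{a_0}$ has at most one parabolic cycle, and such a cycle carries a single cycle of attracting petals. There is no parabolic cycle if $1/2$ is preperiodic.
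\item[(b)] A point $b$ of period $k$ and multiplier $1$ for $f_{a_0}$ is not a limit of points of a fixed period $N\neq k$ for $f_a$, as $a\to a_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Each cycle of attracting petals attracts a critical point with infinite orbit \cite[\S10]{Mi2}, and only $1/2$ is available. This proves (a). In (b) we may assume $k\mid N$. Then $f_{a_0}^N(w)-w$ and $f_{a_0}^k(w)-w$ vanish to the same order at $b$, so the holomorphic function $(f_a^N(w)-w)/(f_a^k(w)-w)$ has no zero near $(a_0,b)$.
\end{proof}

For any quadratic map, let $\sigma_1,\sigma_2,\sigma_3$ be the elementary symmetric functions of the multipliers at the fixed points. Milnor~\cite[\S3]{Mi1} showed that $\sigma_3=\sigma_1-2$ and that the $2$-cycle has multiplier $\lambda=2\sigma_1+\sigma_2$. Some fixed point has a nonzero multiplier $1/\alpha$. Moving it to $\infty$ and its other preimage to $0$ gives the form $\alpha z+\beta+\gamma/z$, with $\gamma\neq0$. Setting $\tau=\beta^2/(\alpha\gamma)$, one computes
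\begin{equation}\label{eq:lambda}
\sigma_1=\alpha^{-1}+4\alpha-2-\alpha\tau,\qquad \lambda=(1+2\alpha)^2-(1+\alpha)^2\tau.
\end{equation}
After a further scaling, over an extension of total degree at most $6$, the map becomes
\begin{equation}\label{eq:sym}
\alpha(z+\theta+1/z),\qquad\theta^2=\tau.
\end{equation}

\section{Normal forms for realizable graphs}\label{sec:normal}

Regard $a$ as a variable, and let $\Omega$ be an algebraic closure of $\CC(a)$. A \emph{configuration} is a finite set $S\subset\PP^1(\Omega)$ that contains $0,1,\infty$, is stable under $f$ and $w\mapsto1-w$, and contains the third fixed point of $f$ if it contains two. We let $X(S)$ be the smooth projective curve with function field $\CC(a,S)$, and call its genus the \emph{genus} of $S$. The curve $X(u)$ of a single point $u$ is defined in the same way.

Let $b,b'$ be distinct fixed points, and choose points with
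\[
f(s)=1,\quad f(y)=s,\quad f(y')=1-s,\quad f(z)=y,\quad f(x)=1-b,\quad f(t)=x.
\]
They satisfy
\begin{gather*}
a=s^2-s,\qquad s=y^2-y+1,\qquad z^2-z=(y-1)(y^2-y+1),\\
(2y-1)^2+(2y'-1)^2=-2,\qquad b^2+bb'+b'^2=b+b',\\
a=b^3-b^2,\qquad x^2-x+b^2=0,\qquad t^2-t=(1-x)(b-1).
\end{gather*}
These points generate the first eleven configurations of Table~\ref{table}, and the equations give models of their curves over $\QQ$. We quote the following from \cite[\S\S3--4]{CV}, where part of it was obtained by computer. It is used only for Theorem~\ref{thm:graphs}.

\begin{prop}[Canci--Vishkautsan]\label{prop:CV}
The curves of the configurations in Table~\ref{table} are geometrically irreducible, and are birational over $\QQ$ to the curves listed there. The curves of pairs $(a,w)$ with $w$ of period $5$ and $6$ are geometrically irreducible, of genus $4$ and $15$.
\end{prop}

\section{Bounds on periods}\label{sec:periods}

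Let $L$ be a finite extension of $\QQ_p$, with ring of integers $\OO$, maximal ideal $\mm=(\pi)$ and valuation $\ord$. Bounds of the following kind are well known (see \cite{MS}); we include a short proof.

\begin{lem}\label{lem:disc}
If $F\in\OO[[T]]$ and $F(0)\in\mm$, then the periodic points of $F$ in $\mm$ have period at most $2eq$. If $\phi$ has good reduction over $L$, then its $L$-rational periodic points have period at most $4eq^2$.
\end{lem}

\begin{proof}
The series $G(T)=F(\pi T)/\pi$ lies in the Tate algebra $\OO\langle T\rangle$ and is affine modulo $\pi$. If its reduction is constant, then $G$ is a strict contraction of $\OO$ and the period is $1$. Otherwise $H=G^r\equiv T\pmod\pi$ for some $r\leq q$.

If $H\equiv T\pmod{\pi^j}$, the operator $\Delta\colon h\mapsto h\circ H-h$ has norm at most $|\pi|^j$. Expanding $(1+\Delta)^p$ gives $H^p\equiv T\pmod{\pi^{\min(j+e,\,pj)}}$. Let $k\geq0$ be least with $p^k>e/(p-1)$. Then $p^k\leq2e$ and $H^{p^k}\equiv T\pmod{\pi^{p^k}}$. By Poonen's theorem~\cite{Po2}, the $n$-th iterate of an element of $\OO\langle T\rangle$ that is congruent to $T$ modulo $p^c$, with $c>1/(p-1)$, is given by a series in $\OO\langle T,n\rangle$. At a periodic point, this series in $n$ takes one value infinitely often, so it is constant. Hence the period divides $rp^k\leq2eq$.

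For a map with good reduction, the residue class of a periodic point returns to itself after at most $q+1$ steps, and the return map is a series $F$ as above.
\end{proof}

The next proposition gives the same bound for certain maps that do not even have potentially good reduction.

\begin{prop}\label{prop:bad}
Let $\phi$ be a quadratic map over $L$ with an $L$-rational fixed point whose multiplier has absolute value greater than $1$. Suppose that $\lambda\in\OO$, that $\lambda\not\equiv1\pmod\mm$, and that $(1-\lambda)(x^2+x)+1$ has no root in $\OO/\mm$. Then the $L$-rational periodic points of $\phi$ have period at most $4eq^2$.
\end{prop}

\begin{proof}
Write $\phi=\alpha z+\beta+\gamma/z$ over $L$, with $A=\ord\alpha>0$. By \eqref{eq:lambda}, $\tau\equiv1-\lambda$ is a unit. The substitution $z=\beta x/\alpha$ gives
\[
\phi(x)=\alpha\,\frac{x^2+x+\kappa}{x},\qquad\kappa=1/\tau.
\]
The numerator has no root modulo $\mm$, so $|x^2+x+\kappa|=\max(1,|x|^2)$ for all $x\in L$. For $x\in L^*$ this implies
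\begin{equation}\label{eq:tent}
\ord\phi(x)=A-|\ord x|
\end{equation}
and
\begin{equation}\label{eq:series}
\frac{\phi(x(1+T))}{\phi(x)}=\frac1{1+T}\left(1+\frac{(2x^2+x)T+x^2T^2}{x^2+x+\kappa}\right)\in1+T\OO[[T]].
\end{equation}
In particular $\phi$ induces a self-map of $L^*/(1+\mm)$.

The periodic points of $n\mapsto A-|n|$ lie in $[0,A]$, where this map is an involution. By \eqref{eq:tent}, a cycle in $L^*$ therefore meets at most $2(q-1)$ classes of $L^*/(1+\mm)$. If $x$ is a point of the cycle, then $\phi^m(x)\in x(1+\mm)$ for some $1\leq m\leq2(q-1)$. By \eqref{eq:series}, Lemma~\ref{lem:disc} applies to $F(T)=\phi^m(x(1+T))/x-1$, so the period of $x$ is at most $2eqm$. The only periodic point outside $L^*$ is the fixed point $\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Over $\CC$ the periods are unbounded. Three cases remain.

\smallskip\noindent\textbf{The case $q\equiv2\pmod3$.}
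If $|a|=1$, then $f$ has good reduction. If $|a|>1$ and $c\in L^*$ is periodic, then $a/c^3$ is a unit by Lemma~\ref{lem:size}(b). The substitution $w=cx$ gives the map $(a/c^3)/(x^2-x/c)$, which has good reduction. In both cases Lemma~\ref{lem:disc} applies.

If $|a|<1$, Hensel's lemma gives a root $b\in1+\mm$ of $b^2(b-1)=a$. It is a fixed point whose multiplier $(1-2b)/(b-1)$ has absolute value greater than $1$. Since $\lambda=0$ and $x^2+x+1$ has no root in $\mathbb F_q$, Proposition~\ref{prop:bad} applies.

\smallskip\noindent\textbf{The case $q\not\equiv2\pmod3$.}
Choose $b\in1+\mm$, $b\neq1$, such that $x^2-x+b^2$ has a simple root $x\in L$. If $q\equiv1\pmod3$, any $b$ will do by Hensel's lemma. If $p=3$, take $b=2/5$ and $x=1/5$. Both $x$ and $1-x$ are units. For $a=b^2(b-1)$ we have $x\mapsto1-b\mapsto b\mapsto b$. Neither $x$ nor $1-b$ is critical, so $f^2$ has an analytic local inverse $\chi$ over $L$ with $\chi(b)=x$.

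Every unit $u$ has a unique preimage $\psi(u)\in1+\mm$, and we have $\psi(b)=b$ and $|\psi(u)-\psi(u')|=|a|\,|u-u'|$. For all large $k$, the map $\chi\circ\psi^k$ is therefore a contraction of $x+\mm$ into itself. Its fixed point $u$ satisfies $f^{k+2}(u)=u$, and the intermediate iterates lie in $\mm\cup(1+\mm)$. So $u$ has period $k+2$.

\smallskip\noindent\textbf{The case $L=\RR$.}
It is enough to place each cycle of length at least $3$ in an interval on which $f$ is monotone, as this is absurd.

Let $a>0$. For $0<w<1$ we have $f(w)<0$, so $0<f^2(w)<w$ by \eqref{eq:second}. Hence no cycle meets $(0,1)$. Since $f$ is negative only on $(0,1)$, the cycle lies in $(1,\infty)$, where $f$ is monotone.

Let $a<0$. Then $f$ maps $(-\infty,0)\cup(1,\infty)$ into $(-\infty,0)$, where it is monotone, so we may assume that the cycle lies in $(0,1)$. Let $M=f(x)$ be its largest point, with $x<M$ in the cycle. Since $f$ increases on $[1/2,1)$ and $f(M)\leq M$, we have $x<1/2$. The minimum of $f$ on $(0,1)$ is $4|a|$, so $x\geq4|a|=4Mx(1-x)$. This gives $M<1/2$, and $f$ is monotone on $(0,1/2)$.
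\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lambda}]
A place as in the statement exists by Chebotarev's theorem. Let $L$ be the completion. Then $\lambda\in\OO$, and the conditions on $\lambda$ in Proposition~\ref{prop:bad} hold, because $(1-\lambda)(x^2+x)+1$ has discriminant $(\lambda-1)(\lambda+3)$. The multipliers at the fixed points are the roots of
\[
T^3-\sigma_1T^2+(\lambda-2\sigma_1)T-(\sigma_1-2).
\]
If $|\sigma_1|>1$, exactly one root has absolute value greater than $1$. The corresponding fixed point is $L$-rational, and Proposition~\ref{prop:bad} applies. If $|\sigma_1|\leq1$, the roots are integral, and one of them is a unit since $\sigma_1-\sigma_3=2$. Use this fixed point to obtain the form \eqref{eq:sym}. Then $\alpha$ is a unit and $\theta$ is integral by \eqref{eq:lambda}. So $\phi$ acquires good reduction over an extension of degree at most $6$, and Lemma~\ref{lem:disc} gives the bound $4eq^{12}$.

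Ji and Xie \cite[Theorem 1.9]{JX} proved the following. Take a non-isotrivial family of endomorphisms of $\PP^1$ over a curve and a marked point, both defined over a number field, and fix $D$. Then the number of iterated preimages of degree at most $D$ of the marked point is bounded uniformly over all parameters of degree at most $D$.

For each $N\leq4eq^{12}$, consider the curve of triples $(\alpha,\theta,P)$ such that $\alpha\neq0$, $(1+\alpha)^2\theta^2=(1+2\alpha)^2-\lambda$, and $P$ is fixed by the $N$-th iterate of \eqref{eq:sym}. As $\lambda\neq1$, the multiplier $1/\alpha$ is nonconstant on each component, so each component carries a non-isotrivial family. Apply the theorem to these finitely many families, with marked point $P$ and $D=6[K:\QQ]$.
\end{proof}

\section{Ramification and bounds on preperiods}\label{sec:ram}

Fix $a_0\in\CC^*$, and for the next two lemmas write $f=f_{a_0}$ and $v=-4a_0$. The pushforward of a quadratic differential $\Theta(w)\,dw^2$ is given by $(f_*\Theta)(u)=\sum_{f(w)=u}\Theta(w)/f'(w)^2$.

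\begin{lem}\label{lem:contract}
Let $\Theta\neq0$ be a meromorphic quadratic differential on $\PP^1$. Suppose that its poles are simple, except possibly for double poles along a cycle whose multiplier has modulus $1$. Then $f_*\Theta\neq\Theta$.
\end{lem}

\begin{proof}
Choose a small neighborhood $U$ of $\{0,\infty\}$ with $f(U)\subset U$, and a small disc $W$ about $1$ with $f(W)\subset U$. If there are double poles along a cycle $(b_i)$, let $U_\epsilon$ be the union of the discs with center $b_i$ and radius $\epsilon|(f^i)'(b_0)|$. Otherwise let $U_\epsilon=\emptyset$. The set $U_\epsilon\setminus f^{-1}(U_\epsilon)$ lies within $O(\epsilon^2)$ of the boundary circles, so its $|\Theta|$-area is $O(\epsilon)$. For $V=\PP^1\setminus(U\cup U_\epsilon)$ and small $\epsilon$ we get
\[
\int_V|f_*\Theta|\leq\int_{f^{-1}(V)}|\Theta|\leq\int_V|\Theta|-\int_W|\Theta|+O(\epsilon)<\int_V|\Theta|<\infty.\qedhere
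\]
\end{proof}

Let $\delta=a\,\partial/\partial a$, evaluated at $a_0$, so that $\delta f_a=f$. Put $c_i(a)=f_a^i(-4a)$.

\begin{lem}\label{lem:trans}\quad
\begin{enumerate}
\item[(a)] If $b_0$ has period $k$ and multiplier $1$, then $(\delta f_a^k)(b_0)\neq0$.
\item[(b)] If a cycle has multiplier $\nu\neq1$ with $|\nu|=1$, then $\delta\nu\neq0$ along its holomorphic continuation.
\item[(c)] If $a_0$ is a zero of $c_m-1$, it is simple. If $a_0$ is a zero of $c_j+c_{j+N}-1$ with $N\geq1$, and no $c_i(a_0)$ is $\infty$, it is simple.
\end{enumerate}
\end{lem}

\begin{proof}
Let
\[
Q_x=\frac{x(x-1)\,dw^2}{w(w-1)(w-x)},\qquad Q_0=Q_1=0.
\]
For $x\neq0,1$, summing over the two preimages $w$ and $1-w$ gives
\begin{equation}\label{eq:push}
f_*Q_x=\frac{a_0(1-2x)\,dw^2}{w(w-v)(w-f(x))}=\frac1{f'(x)}\Bigl(Q_{f(x)}-\frac{f(x)}vQ_v\Bigr).
\end{equation}
The last expression requires $x\neq1/2$, and $f_*Q_{1/2}=0$.

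(a) Put $b_i=f^i(b_0)$ and $r_i=1/(f^i)'(b_0)$; both sequences have period dividing $k$. For $\Theta=\sum_{i=1}^k r_iQ_{b_i}$, formula \eqref{eq:push} gives $\Theta-f_*\Theta=(\sum r_ib_i)Q_v/v$. By the chain rule $\sum r_ib_i=(\delta f_a^k)(b_0)$, which is therefore nonzero by Lemma~\ref{lem:contract}.

(b) Let $(b_i)$ be the cycle. As $\nu\neq1$, there are numbers $r_i$, indexed by the cycle, with $r_i-r_{i+1}f'(b_i)=f''(b_i)/f'(b_i)$. Put $Q_x'=\partial Q_x/\partial x$ and $\Theta=\sum(Q'_{b_i}+r_iQ_{b_i})$. Formula \eqref{eq:push} and its derivative in $x$ give
\[
\Theta-f_*\Theta=\sum(1+r_ib_i)\,Q_v/v.
\]
Since $\delta b_{i+1}=f'(b_i)\,\delta b_i+b_{i+1}$, we also have
\[
\frac{\delta\nu}\nu=\sum\Bigl(1+\frac{f''(b_i)}{f'(b_i)}\,\delta b_i\Bigr)=\sum(1+r_ib_i).
\]
Now apply Lemma~\ref{lem:contract}.

(c) We have $\delta c_0=c_0\neq0$ and $\delta c_{i+1}=f'(c_i)\,\delta c_i+c_{i+1}$. When $c_0,\dots,c_{m-1}$ avoid $0,1,\infty,1/2$, put $\Theta_m=\sum_{i<m}(f^{m-i})'(c_i)Q_{c_i}$. Then \eqref{eq:push} gives
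\begin{equation}\label{eq:orbit}
\Theta_m-f_*\Theta_m=(\delta c_m)Q_v/v-Q_{c_m}.
\end{equation}
Suppose that $m$ is the first index with $c_m\in\{1,1/2\}$. We claim that $\delta c_m\neq0$. Otherwise $m\geq1$, and $\Theta_m+Q_{c_m}$ is fixed by $f_*$ and has a pole at $c_0$, contrary to Lemma~\ref{lem:contract}. This proves the first assertion.

Now let $c_j+c_{j+N}=1$, so that $c_{j+1}=c_{j+N+1}$. If $1/2$ is periodic, then $c_j$ and $c_{j+N}$ are periodic with the same image, so both equal $1/2$. The recursion for $\delta c_i$ starts afresh after each visit to $1/2$. Hence $\delta(c_j+c_{j+N})=2\,\delta c_m\neq0$, with $m$ as above.

If $1/2$ is not periodic, then no $c_i$ equals $1/2$, and $c_j$ is not periodic. Suppose that $\delta(c_j+c_{j+N})=0$. As $f'(c_j)=-f'(c_{j+N})$, we get $\delta c_{j+1}=\delta c_{j+N+1}$. By \eqref{eq:orbit}, $\Theta_{j+N+1}-\Theta_{j+1}$ is fixed by $f_*$. The coefficient of $Q_{c_j}$ in it is $f'(c_j)\bigl((f^N)'(c_{j+1})-1\bigr)$, which is nonzero by Lemma~\ref{lem:parabolic}(a). This contradicts Lemma~\ref{lem:contract}.
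\end{proof}

We return to the generic map $f$ over $\Omega$. Lemma~\ref{lem:size} applies to the absolute value attached to a point $P$ of any of our curves. In particular, if $a(P)\in\CC^*$, then every preperiodic point other than $\infty$ has a finite value at $P$.

\begin{lem}\label{lem:zeros}
Let $u\in\Omega$ be preperiodic but not periodic, and let $d$ be the degree of $a$ on $X(u)$. Then $h=1+4a/u$ has at least $d/2$ zeros on $X(u)$. They are simple, and they lie over distinct values of $a$ in $\CC^*$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:size}(a), each pole of $a$ is a pole of $h$ of at least half the order, so $\deg h\geq d/2$. By \eqref{eq:pre} and Lemma~\ref{lem:size}(c), $h$ has no zero over $a=0$. Let $P$ be a zero, and put $a_0=a(P)\in\CC^*$.

If the orbit of $u$ contains $\infty$, then $F(a,u)=0$ for some $F=f_a^m(u)-1$. Otherwise the same holds for some $F=f_a^j(u)+f_a^{j+N}(u)-1$, and the orbit of $u(P)$ avoids $\infty$. By Lemma~\ref{lem:trans}(c), the restriction of $F$ to the line $u=-4a$ has a simple zero at $a_0$. So the plane curve $F=0$ is smooth at $(a_0,-4a_0)$ and transverse to this line. Hence $P$ is the only point of $X(u)$ above $(a_0,-4a_0)$, and $u+4a$ is a local parameter at $P$.
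\end{proof}

\begin{prop}\label{prop:tails}
Given $N$ and $D$, there is a bound for the preperiod of $u_0$ under $f_{a_0}$, valid whenever $a_0$ and $u_0$ lie in a number field of degree at most $D$ and the orbit of $u_0$ ends in an $N$-cycle.
\end{prop}

\begin{proof}
Let $u_1\in\Omega$ have preperiod $1$, and let $f(u_{m+1})=u_m$. Write $g_m$ and $\gamma_m$ for the genus and gonality of $X(u_m)$. By \eqref{eq:pre}, Lemma~\ref{lem:zeros} and induction, $X(u_{m+1})\to X(u_m)$ has degree $2$ and has $R_m\geq2^{m-2}$ branch points. A function of degree $\gamma_{m+1}$ on $X(u_{m+1})$ either comes from $X(u_m)$, so that $\gamma_{m+1}\geq2\gamma_m$, or generates the quadratic extension. In the second case the Castelnuovo--Severi inequality gives
\[
2g_m-1+R_m/2=g_{m+1}\leq2g_m+\gamma_{m+1}-1.
\]
It follows that $\gamma_m\geq2^{m-4}$ for all $m$.

Fix $m$ with $2^{m-4}>2D$. If $u_0$ has preperiod at least $m$, replace it by its iterate of preperiod exactly $m$. Then $(a_0,u_0)$ lies on a component of the curve $f_a^{m+N}(u)=f_a^m(u)$. The generic point of this component has preperiod exactly $m$, because specialization cannot increase the preperiod. So the component has gonality greater than $2D$. By Frey's consequence~\cite{Fr} of Faltings' theorem, such a curve has only finitely many points of degree at most $D$. Thus only finitely many $a_0$ occur. For each of them, Northcott's theorem leaves finitely many preperiodic points of degree at most $D$.
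\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ub}]
Let $D=[K:\QQ]$. For a twist of $z^{-2}$, the preperiodic points correspond to $0$, $\infty$ and roots of unity in a field of degree at most $6D$, so their number is bounded in terms of $D$. It remains to consider $f_a$ with $a\in K^*$.

By Chebotarev's theorem, some place of $K$ not above $3$ is inert in $K(\sqrt{-3})$, and it has $q\equiv2\pmod3$. If any place with this congruence lies above $p$, Theorem~\ref{thm:local} bounds the periods by $4Dp^{2D}$. If $K$ has a real place, it bounds them by $2$. Proposition~\ref{prop:tails} then bounds the preperiods. Hence all points of $\PrePer(f_a,K)$ satisfy
\begin{equation}\label{eq:M}
f_a^{2M}(w)=f_a^M(w)
\end{equation}
for one integer $M\geq1$ with the stated dependence. This equation has at most $4^M+2^M$ solutions.
\end{proof}

\section{Inadmissibility results}\label{sec:inadmissible}

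We now show that a configuration without a $3$-cycle has genus at least $2$ unless it appears in Table~\ref{table}. We use the following consequence of the implicit function theorem.
\begin{quote}
$(*)$ Let $u\in\Omega$ be preperiodic, and let $P\in X(u)$ have $a(P)\in\CC^*$. Suppose that the cycle in the orbit of $u$ does not specialize at $P$ to a parabolic cycle, and that no non-periodic point of the orbit specializes to $1/2$. Then $a$ is unramified at $P$.
\end{quote}
The first step does not require the dynatomic curves to be irreducible.

\begin{prop}\label{prop:long}
If $w_0\in\Omega$ has period $N\geq5$, then $X(w_0)$ has genus at least $2$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:CV} we may assume $N\geq7$. Put $w_i=f^i(w_0)$ and $\mu=(f^N)'(w_0)$. By Lemma~\ref{lem:size}, the polar divisor of $a$ is three times that of each $w_i$. So the $w_i$ have a common degree $n$, the degree of $a$ is $3n$, and the ramification of $a$ over $\infty$ totals at least $2n$.

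By \eqref{eq:cycle}, $\mu=(-2)^N$ over $a=\infty$. The zeros of $w_i-1$ lie over $a=0$, where no $1-2w_j$ vanishes by Lemma~\ref{lem:size}(c). Hence $\mu$ has degree $Nn$.

\smallskip\noindent\textbf{Step 1: $\mu-1$ has no zero over $a=0$.}
Suppose that $P$ is such a zero. It is not a pole of $\mu$, so no $w_i(P)$ equals $1$.

Assume first that some $w_i(P)$, say $w_0(P)$, is nonzero. By \eqref{eq:second}, $w_{2j+1}(P)=0$ and $w_{2j}(P)=\rho^j(w_0(P))\neq0$ for all $j$. So $N$ is even, and $w_0(P)$ is a nonzero periodic point of $\rho$. As $\prod_{j<N/2}(1-w_{2j}(P))=1$, formula \eqref{eq:cycle} gives $(\rho^{N/2})'(w_0(P))=\mu(P)=1$. But the quadratic polynomial $\rho$ has only one parabolic cycle, namely its fixed point $0$.

Assume next that all $w_i(P)=0$, and put $d_i=w_{i+2}-w_i\neq0$. By \eqref{eq:diff}, the ratio $d_{i+1}/d_i$ is $-w_{i+1}/w_{i+2}$ times a function with value $1$ at $P$. By \eqref{eq:second}, $w_{i+1}/w_{i+3}$ has value $1$ at $P$. Hence so does $d_{i+2}/d_i$. The sum $\sum_{j=0}^{N-1}d_{2j}/d_0$ then has value $N$ at $P$, although it vanishes identically.

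\smallskip\noindent\textbf{Step 2: ramification at the zeros of $\mu-1$.}
Let $P$ be a zero, so that $a_0=a(P)\in\CC^*$. The point $w_0(P)$ has some period $k\mid N$ and a multiplier $\nu$ with $\nu^{N/k}=1$.

If $\nu=1$, then $k=N$ by Lemma~\ref{lem:parabolic}(b). Differentiating $f_a^N(w_0)=w_0$ gives $(1-\mu)\,dw_0=(\partial_af_a^N)(w_0)\,da$. By Lemma~\ref{lem:trans}(a),
\[
\ord_P(da)\geq\ord_P(\mu-1).
\]

If $\nu\neq1$, then $k$ divides $N/\ell$ for some prime $\ell\mid N$. Let $b(a)$ be the holomorphic continuation of $w_0(P)$ as a point of period $k$, put $\xi=w-b(a)$, and write
\begin{equation}\label{eq:Phi}
f_a^N(w)-w=\xi\,\Phi(a,\xi).
\end{equation}
Then $\Phi(a,0)=\nu(a)^{N/k}-1$, so $\partial_a\Phi(a_0,0)\neq0$ by Lemma~\ref{lem:trans}(b). On $X(w_0)$ near $P$ we have $\Phi=0$, and therefore $\mu-1=\xi\,\partial_\xi\Phi$ and $\partial_a\Phi\,da=-\partial_\xi\Phi\,d\xi$. Since $\xi$ divides $f_a^{N/\ell}(w)-w$, we obtain
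\[
\ord_P(da)\geq\ord_P(\mu-1)-\ord_P(w_{N/\ell}-w_0).
\]

\smallskip\noindent\textbf{Step 3: the genus.}
Each $w_{N/\ell}-w_0$ is nonzero and has at most $n$ zeros, counted with multiplicity. Let $\omega(N)$ be the number of primes dividing $N$. By Steps 1 and 2, the ramification of $a$ over $\CC^*$ totals at least $(N-\omega(N))n$. The Riemann--Hurwitz formula gives
\[
2g-2\geq-6n+2n+(N-\omega(N))n\geq(N-\log_2N-4)n>0.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:four}
A configuration without a $3$-cycle that properly contains a configuration of type C4 has genus at least $2$.
\end{prop}

\begin{proof}
Let $w$ have period $4$ and put $X=X(w)$. By Proposition~\ref{prop:CV}, $X$ has genus $0$, and $a$ has degree $12$ on it, the number of points of period $4$. By Lemma~\ref{lem:zeros}, adjoining a preimage of some $1-f^i(w)$ gives a double cover of $X$ with at least $6$ branch points, hence of genus at least $2$. In view of Proposition~\ref{prop:long}, it remains to adjoin a point $w'$ of one of the three kinds below. In each case, let $d'$ be the degree of $a$ on $X(w')$. We choose $P'\in X(w')$, and let $e'$ be the ramification index of $a$ at $P'$.
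\begin{itemize}
\item If $f(w')=1$, take $w'(P')=1/2$. Then $(d',e')=(2,2)$, and there is no parabolic cycle at this parameter.
\item If $w'$ is fixed, take $w'(P')=2/3$. Then $(d',e')=(3,2)$, and this fixed point has multiplier $1$. By Lemma~\ref{lem:parabolic}(b), $w$ cannot specialize to it.
\item If $w'$ lies in another $4$-cycle, take the parameter for which $(1+i)/(2+i)$ is a fixed point; its multiplier is $i$. By Lemma~\ref{lem:parabolic}(a) it has four petals, so it is a fixed point of $f^4$ of multiplicity $5$. In \eqref{eq:Phi} with $N=4$, the germ $\Phi=0$ is then smooth, has degree $4$ over the $a$-line, and carries a single $4$-cycle. It defines a point $P'$ with $(d',e')=(12,4)$. As $w$ lies in a different cycle, it does not specialize to this fixed point when $w'$ does.
\end{itemize}
Let $Y$ be the curve with function field $\CC(a,w,w')$, and let $m$ be its degree over $X$. By Lemma~\ref{lem:parabolic}(a) and $(*)$, every point of $Y$ above $P'$ maps to a point of $X$ at which $a$ is unramified. The degree of $Y$ over $X(w')$ is $12m/d'$. So the ramification of $Y\to X$ totals at least $12m(e'-1)/d'\geq3m$, and $2g(Y)-2\geq m>0$.
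\end{proof}

\begin{prop}\label{prop:step}
Let $S\subsetneq S'$ be configurations with no cycle of length at least $3$. Then $X(S')\to X(S)$ is ramified.
\end{prop}

\begin{proof}
Suppose first that $S'\setminus S$ contains a fixed point $b'$, so that $S$ has at most one fixed point. At $a=-4/27$ the roots of $T^3-T^2-a$ are $2/3,2/3,-1/3$, and the Galois group of this cubic over $\CC(a)$ is $S_3$. So there is a point of $X(S')$ at which $b'$ has value $2/3$ and the fixed point of $S$, if any, has value $-1/3$. At this parameter $1/2$ is not preperiodic, by Lemma~\ref{lem:parabolic}(a). By $(*)$, $X(S)$ is unramified over the $a$-line there, whereas $X(b')$ is ramified.

Otherwise there is a non-periodic point $u\in S$ whose two preimages lie in $S'\setminus S$. We choose a zero of $h=1+4a/u$ on $X(u)$ at which $1/2$ is not periodic. If the orbit of $u$ contains $1$, any zero will do. If the orbit ends in a fixed point, then $a$ has degree at least $3$ on $X(u)$, and Lemma~\ref{lem:zeros} gives zeros over two distinct parameters. At such a zero $1/2$ can be periodic only if it is fixed, that is, only if $a=-1/8$. Let $P\in X(S')$ lie above the chosen zero. There is no parabolic cycle at $P$, since $1/2$ is preperiodic there.

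We claim that no $w\in S$ has $w(P)=1/2$. Otherwise $u'=f(w)$ differs from $u$ and has the same value at $P$. Distinct periodic points of $S$ have distinct values at $P$, so $f^i(u)=f^i(u')$ for large $i$. For the last $i$ at which these two points differ, their sum is $1$, so both have value $1/2$ at $P$. This makes $1/2$ periodic, a contradiction.

By the claim and $(*)$, $X(S)$ is unramified over the $a$-line, and hence over $X(u)$, at the image of $P$. So $h$ has a simple zero at that point of $X(S)$. By \eqref{eq:pre}, $h$ is a square on $X(S')$.
\end{proof}

\begin{prop}\label{prop:list}
The configurations of genus at most $1$ without a $3$-cycle are exactly those of the types in Table~\ref{table}.
\end{prop}

\begin{proof}
Let $S$ be such a configuration. If $S$ has a cycle of length at least $4$, then it has type C4 by Propositions~\ref{prop:long} and~\ref{prop:four}. Assume that it has none. If $S$ contains one of the four configurations of genus $1$ in the table, then it equals that configuration by Proposition~\ref{prop:step}, since a ramified cover of a curve of genus $1$ has larger genus.

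Assume that $S$ contains none of these four. If $S$ has no fixed point, the absence of N2E2 leaves R2P1, R2P3, R2P5 and N2E5. If $S$ has a fixed point, then it has no preimage of $1$, by the absence of N2E1. With one fixed point, the absence of N2E3 leaves R2P2 and R2P6. With three, the absence of N2E4$^+$ leaves R2P7. The converse is Proposition~\ref{prop:CV}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graphs}]
Embed $K$ in $\CC$ and discard the class of $z^{-2}$. Take $M$ as in \eqref{eq:M} and divisible by $4$. Let $\Sigma\subset\PP^1(\Omega)$ be the set of solutions of \eqref{eq:M} for the generic map; it contains the configurations of the table. For all but finitely many $a_0\in K^*$, specialization at a place of $K(a,\Sigma)$ above $a_0$ is a bijection from $\Sigma$ to the solutions for $f_{a_0}$. Under this bijection, $\PrePer(f_{a_0},K)$ corresponds to the set $S\subset\Sigma$ of points fixed by the decomposition group.

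The set $S$ is a configuration, it has no $3$-cycle by Lemma~\ref{lem:three}, and the place has degree $1$ on $K(a,S)$. Suppose that the same $S$ arises for infinitely many $a_0$. Then the smooth curve with function field $K(a,S)$ has infinitely many $K$-points. It is therefore geometrically irreducible and, by Faltings' theorem, of genus at most $1$. By Proposition~\ref{prop:list}, $S$ appears in the table. The condition in the last column says precisely that its curve has infinitely many $K$-points. As $\Sigma$ is finite, this proves the first assertion and the necessity of the conditions.

Conversely, let $S$ be in the table and let its curve have infinitely many $K$-points. Almost all of them give, as above, a configuration $S'\supseteq S$. If $S$ has genus $1$, then every $S'\neq S$ has genus at least $2$ and arises only finitely often.

If $S$ has genus $0$, we use Hilbert's irreducibility theorem; compare Faber's treatment~\cite{Fa} of quadratic polynomials. It gives infinitely many $K$-points for which $S'=\Sigma\cap\PP^1(K(a,S))$. This $S'$ has the same curve as $S$, so it is in the table. If $S'\neq S$, then Proposition~\ref{prop:step} forces $S'$ to have type C4, and $S$ then has type R2P1. This is impossible, since $a$ has degree $12$ on one curve and degree $1$ on the other. Hence $S'=S$.
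\end{proof}

\section{Graph table}

Every graph in Table~\ref{table} contains $1\to\infty\rightleftarrows0$. Its other vertices are the points shown in the second column, together with the companion $1-w$ of each such point $w$, which has the same image as $w$. The points $b,b',b''$ are fixed. The labels are those of \cite{CV}, except for C4 and for N2E4$^+$, which is N2E4 with the third fixed point and its companion added and has the same curve as N2E4. The curves are
\begin{align*}
C&\colon X^2+Y^2+Z^2=0, & E_{11}&\colon Y^2+Y=X^3-X^2,\\
E_{15}&\colon Y^2+XY+Y=X^3+X^2, & E_{19}&\colon Y^2+Y=X^3+X^2+X.
\end{align*}
The conic $C$ has a $K$-point exactly when $-1$ is a sum of two squares in $K$.

\begin{table}[ht]
\caption{Graphs that can occur infinitely often over a number field $K$ with $\sqrt{-3}\notin K$}\label{table}
\begin{tabular}{|l|l|c|c|l|}\hline
ID & Generating points & Vertices & Curve & Condition\\ \hline\hline
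R2P1 & none & 3 & $\PP^1$ & none\\ \hline
R2P2 & $b$ & 5 & $\PP^1$ & none\\ \hline
R2P3 & $s\to1$ & 5 & $\PP^1$ & none\\ \hline
R2P5 & $y\to s\to1$ & 7 & $\PP^1$ & none\\ \hline
R2P6 & $x\to1-b\to b$ & 7 & $\PP^1$ & none\\ \hline
R2P7 & $b,\ b',\ b''$ & 9 & $\PP^1$ & none\\ \hline
N2E1 & $s\to1,\ \ b$ & 7 & $E_{11}$ & $E_{11}(K)$ infinite\\ \hline
N2E2 & $z\to y\to s\to1$ & 9 & $E_{19}$ & $E_{19}(K)$ infinite\\ \hline
N2E3 & $t\to x\to1-b\to b$ & 9 & $E_{19}$ & $E_{19}(K)$ infinite\\ \hline
N2E4$^+$ & $x\to1-b\to b,\ \ b',\ b''$ & 11 & $E_{15}$ & $E_{15}(K)$ infinite\\ \hline
N2E5 & $y\to s\to1,\ \ y'\to1-s$ & 9 & $C$ & $C(K)\neq\emptyset$\\ \hline
C4 & a $4$-cycle & 11 & $C$ & $C(K)\neq\emptyset$\\ \hline
\end{tabular}
\end{table}

\end{document}
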